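\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bm}{\mathbf{m}}
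\newcommand{\bs}{\mathbf{s}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\scal}[2]{\langle #1\,|\,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title[The onset of bias in prime number races]{The onset of bias in prime number races with many contestants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under the generalised Riemann hypothesis and the linear independence hypothesis, each ordering of the prime counts in $n$ reduced classes modulo $q$ has a logarithmic density, which is close to $1/n!$ if $n$ is fixed and $q$ is large. We determine for every modulus how fast $n$ may grow before this symmetry is lost, which settles a question of Feuerverger and Martin. There are two thresholds. Abnormally frequent orderings appear at $n\asymp\log q/\log\log\log q$. Abnormally rare orderings appear at a scale that depends on the divisors of $q$, and that can be as small as $\log q/\log\log q$. We also find the order of the largest logarithmic bias for $n$ up to $q^{1/2-\varepsilon}$, and we show that the Gaussian approximation fails beyond this exponent. When all the classes compete, the most frequent ordering has density $(\varphi(q)!)^{-1+o(1)}$ and the rarest has density $(\varphi(q)!)^{-3/2+o(1)}$. The proofs carry to growing dimension the tilting method of M\'eliot and Nikeghbali for probabilities of cones, and combine it with an entropy bound on the covariance matrix.
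\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q\geq 3$ be an integer, and $a_1,\ldots,a_n$ be distinct reduced residue classes modulo $q$, with $n\geq2$. The \emph{Shanks--R\'enyi prime number race} is the study of the set of real numbers $x$ such that
$$\pi(x;q,a_1)>\pi(x;q,a_2)>\cdots>\pi(x;q,a_n).$$
As is usual in this subject, \emph{we assume throughout} the generalised Riemann hypothesis (GRH), and the linear independence over $\mathbb{Q}$ of the non-negative ordinates of the non-trivial zeros of primitive Dirichlet $L$-functions (LI). Rubinstein and Sarnak \cite{RS94} proved that the set above then has a positive logarithmic density $\delta=\delta(q;a_1,\ldots,a_n)$, and that for $n$ fixed,
\begin{equation}\label{eq:RS}
\lim_{q\to\infty}\ \max_{a_1,\ldots,a_n}\left|n!\,\delta(q;a_1,\ldots,a_n)-1\right|=0.
\end{equation}
Feuerverger and Martin \cite{FM00} asked how long this remains true when $n$ grows with $q$. The transition is known to take place at $n=(\log q)^{1+o(1)}$ \cite{HL18,FHL19}. To our knowledge, its order of magnitude has remained open, and so has the size of the bias after the transition.\medskip

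The number $\delta$ is the probability that a nearly Gaussian vector falls in a cone of mass about $1/n!$, so one needs estimates with a relative error. In fixed dimension, M\'eliot and Nikeghbali \cite{MN22} obtain such estimates as follows. They factor a Gaussian term out of the Laplace transform, tilt the law towards each part of the cone, and approximate the tilted laws by Fourier analysis. The outcome is an integral over a part of the sphere, whose integrand measures a loss of symmetry. We follow this scheme with a dimension that may be a power of $q$. Their theorems do not cover this situation, and we prove the estimates that we need.

\subsection{Notational conventions}
We write $G=(\Z/q\Z)^\times$, $\varphi=\varphi(q)$, $\sigma^2=\varphi\log q$ and $A=\{a_1,\ldots,a_n\}$. The modulus $q$ is always large.
\begin{itemize}
\item The letter $p$ denotes a prime, $\Lambda$ is von Mangoldt's function, $\log_k$ is the $k$-th iterated logarithm, and $L_n=\log_2(8n)\geq1$.
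\item A character $\chi$ of $G$ is induced by a primitive character $\chi^*$ of conductor $q_\chi$.
\item Vectors are written in bold, and $\bh=(h^{(1)},\ldots,h^{(n)})\in\R^n$ is also seen as a function on $G$ supported by $A$. We set $\widehat{\bh}(\chi)=\sum_i h^{(i)}\chi(a_i)$, so that
\begin{equation}\label{eq:parseval}
\sum_\chi|\widehat{\bh}(\chi)|^2=\varphi\,\|\bh\|^2\qquad;\qquad |\widehat{\bh}(\chi)|^2\leq n\,\|\bh\|^2.
\end{equation}
Thus, if $\|\bh\|=1$, then $\mu_\bh(\chi)=|\widehat{\bh}(\chi)|^2/\varphi$ is a probability measure whose atoms are at most $n/\varphi$.
\item Symmetric matrices are compared as quadratic forms, and for matrices $\|\cdot\|$ and $O(\cdot)$ refer to the spectral norm.
\item The constants $c,C>0$ and the implied constants are absolute unless indicated. When $\varepsilon\in(0,\frac12)$ appears, it is fixed and $q\geq q_0(\varepsilon)$.
\end{itemize}
We shall use Gaussian concentration \cite[Theorem 5.6]{BLM13} in the following form. If $f$ is a $1$-Lipschitz function of a standard Gaussian vector and $\Delta=(f-\esper[f])_+$, then $\proba[\Delta>s]\leq\E^{-s^2/2}$, and therefore
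\begin{equation}\label{eq:conc}
\esper[\E^{\theta\Delta^2}]\leq1+4\theta\qquad\text{for }0\leq\theta\leq\tfrac14.
\end{equation}

\subsection{The random model and its Gaussian factor}
For each character $\chi$, let $\gamma$ run over the ordinates of the non-trivial zeros of $L(s,\chi^*)$, and set
$$w_\gamma=\frac{2}{\sqrt{1/4+\gamma^2}}\qquad;\qquad Y_\chi=\sum_{\gamma>0}w_\gamma U_{\chi,\gamma}\qquad;\qquad X^{(i)}=\sum_\chi\Re\left(\chi(a_i)Y_\chi\right),$$
where the $U_{\chi,\gamma}$ are independent and uniform on the unit circle. Let $\rho^{(i)}=\sum_{\chi\text{ real}}\chi(a_i)\leq q^{o(1)}$ be the number of square roots of $a_i$ in $G$. It is shown in \cite{RS94} that
$$\delta=\proba[\bX-\brho\in\cone],\qquad\text{with }\cone=\{\bx\in\R^n\,|\,x^{(1)}>\cdots>x^{(n)}\}.$$
We have included the principal character $\chi_0$, with the zeros of $\zeta$. This adds the same quantity to all the coordinates and does not change the event.

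The covariance matrix $K$ of $\bX$ is given by
$$\bh^tK\bh=\sum_\chi v(\chi)\,|\widehat{\bh}(\chi)|^2,\qquad\text{with }v(\chi)=\sum_{\gamma\in\R}\frac1{1/4+\gamma^2}.$$
Its diagonal entries are equal to $\varphi\bar v$, where $\bar v$ is the mean of the $v(\chi)$. We write the correlation matrix as $R=K/(\varphi\bar v)=I+F$. The log-Laplace transform of $\bX$ is
$$\LL(\bh)=\sum_\chi\sum_{\gamma>0}\log I_0\big(w_\gamma|\widehat{\bh}(\chi)|\big)=\tfrac12\,\bh^tK\bh+\log\psi(\bh),$$
where $I_0$ is the modified Bessel function. The residue $\psi$ is of order four at the origin. It is at most $1$, since $I_0(s)\leq\E^{s^2/4}$; in particular $\bX$ is sub-Gaussian.

Two classical facts will be needed. First, the number of ordinates in $(0,T]$ is $\frac{T}{2\pi}\log\frac{q_\chi T}{2\pi\E}+O(\log q_\chi T)$ for $T\geq4$ \cite[Chapter 14]{MV07}. Hence, for some absolute constant $T_0$,
\begin{equation}\label{eq:zeros}
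\#\{0<\gamma\leq T_0\}\geq16\log3q_\chi\qquad;\qquad\sum_{\gamma>0}w_\gamma^2\asymp\log3q_\chi.
\end{equation}
Second, $v(\chi)=\log q_\chi+2\Re\frac{L'}{L}(1,\chi^*)+O(1)$ for $\chi\neq\chi_0$; see \cite[Section 3]{FM13}. Under GRH one has $\sum_{k\leq x}\Lambda(k)\chi^*(k)\ll\sqrt x\log^2(qx)$ \cite[Chapter 13]{MV07}. So, by partial summation,
\begin{equation}\label{eq:v}
v(\chi)=\log q_\chi-2\Re\sum_{p\leq y}\frac{\chi^*(p)\log p}{p}+O(1),\qquad\text{with }y=(\log q)^4.
\end{equation}
For $\chi=\chi_0$, the same formula holds with an error $O(\log_2q)$.

\subsection{The known ranges}
Denote by $\Pi^+(q,n)$ and $\Pi^-(q,n)$ the maximum and the minimum of $n!\,\delta$ over all the tuples $(a_1,\ldots,a_n)$. One has $\Pi^-\leq1\leq\Pi^+$. Lamzouri \cite{Lam12} extended \eqref{eq:RS} to $n=o(\sqrt{\log q})$. The best results that we know of are the two following ones.

\begin{theorem}[Unbiased races, \cite{HL18}]\label{thm:HL}
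If $2\leq n\leq\log q/(\log_2q)^4$, then
$$\Pi^\pm(q,n)=1+O\!\left(\frac{n(\log n)^4}{\log q}\right).$$
\end{theorem}

\begin{theorem}[Biased races, \cite{FHL19}]\label{thm:FHL}
If $n$ is large enough and $n\leq\varphi$, then
$$\pm\log\Pi^\pm(q,n)\gg\frac{\min(n,\varphi^{1/50})}{\log q}.$$
\end{theorem}

\noindent The transition therefore lies between $\log q/(\log_2q)^4$ and $\log q$. We shall see that it is at neither end of this interval, and that it depends on the arithmetic of $q$.

\subsection{Main results and outline of the article}
For $x\geq2$, set
$$D(q,x)=\max_{d\mid q}\ \min\!\left(1,\frac xd\right)\log d\qquad;\qquad H(q,x)=\log_2(8x)+D(q,x).$$
Notice that $D(q,x)\ll\log x$. We abbreviate $D=D(q,n)$ and $H=H(q,n)$. Define two scales $n_\pm=n_\pm(q)$ by
$$n_+=\frac{\log q}{\log_3q}\qquad;\qquad n_-\,H(q,n_-)=\log q.$$
They satisfy $\log q/\log_2q\ll n_-\ll n_+$. Our main result (Theorem \ref{thm:thresholds}) is that, as $q\to\infty$ with $2\leq n\leq\varphi$,
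\begin{align*}
\Pi^+\to1&\iff n/n_+\to0, & \Pi^+\to\infty&\iff n/n_+\to\infty,\\
\Pi^-\to1&\iff n/n_-\to0, & \Pi^-\to0&\iff n/n_-\to\infty.
\end{align*}
In particular, \emph{Equation \eqref{eq:RS} holds if and only if $n=o(n_-(q))$}. This follows from a quantitative statement (Theorem \ref{thm:size}), which improves on both Theorems \ref{thm:HL} and \ref{thm:FHL}: for $n$ large and at most $q^{1/2-\varepsilon}$,
$$\max_{a_1,\ldots,a_n}|\log(n!\,\delta)|\asymp\frac{n\,H(q,n)}{\log q}.$$
The exponent $\frac12$ cannot be increased. For $n=\varphi$, the extreme densities are $(\varphi!)^{-1+o(1)}$ and $(\varphi!)^{-3/2+o(1)}$ (Theorem \ref{thm:complete}).\medskip

In Section \ref{sec:cov}, we bound the spectral norm of $F$. In Section \ref{sec:cones}, we use the tilting method to express $\delta$ as a spherical integral, and we deduce upper bounds on the bias. In Section \ref{sec:examples}, we construct races that attain these bounds, and we then examine what happens when $n$ exceeds $\sqrt q$.

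\section{Estimates on the covariance matrix}\label{sec:cov}

In this section, $2\leq n\leq\sqrt q$. We first describe $F$ by means of a non-negative kernel on $G$ (Section \ref{subsec:kernel}); this is a convenient form of computations made in \cite{FM13,Lam13}. We then estimate the restriction of this kernel to an arbitrary set of $n$ classes (Section \ref{subsec:norm}).

\subsection{A non-negative kernel}\label{subsec:kernel}
For $d\mid q$, let $N_d$ be the subgroup of the classes $u\equiv1 \pmod{q/d}$, and $P_d=1_{N_d}/|N_d|$. One has $\varphi(d)\leq|N_d|\leq d$. Let $q^{(p)}$ be the largest divisor of $q$ prime to $p$, and $G_p=N_{q/q^{(p)}}$. The group $G$ is the direct product of the $G_p$. Finally, let $T_p$ be the uniform probability on the coset $\{u\in G\,|\,u\equiv p \pmod{q^{(p)}}\}$ of $G_p$. We set $W=V+T$, with
$$V(u)=\sum_{d\mid q}\Lambda(d)\,P_d(u)\qquad;\qquad T(u)=\sum_{p\leq y}\frac{\log p}{p}\left(T_p(u)+T_p(u^{-1})\right).$$
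For such a kernel and $B\subset G$, we denote by $W_B$ the matrix $(W(a/a'))_{a,a'\in B}$, and by $W_B^\circ$ the same matrix with its diagonal replaced by zero. If $\|\bh\|=1$, then $\bh^tW_A\bh=\sum_\chi\mu_\bh(\chi)\widehat W(\chi)$. Here, $\widehat{P_d}(\chi)$ is the indicator of the event $d\mid q/q_\chi$, and $\widehat{T_p}(\chi)=\chi^*(p)$. So, the main term in \eqref{eq:v} is $\log q-\widehat W(\chi)$. Moreover,
\begin{equation}\label{eq:W}
W\geq0\quad;\quad\sum_{u\in G}W(u)\ll\log q\quad;\quad W(1)\ll\log_2q\quad;\quad W(u)\ll1\ \text{ if }u\neq1.
\end{equation}
For the last bound, notice that $u\neq1$ belongs to at most one $G_p$, that at most two primes $p\nmid q$ contribute to $T(u)$, and that $T_p\leq1/(p-1)$ if $p\mid q$.

\begin{lemma}\label{lem:basic}
One has $\bar v=\log q+O(\log_2q)$ and $\bar vF=-W_A^\circ+O(1)$. Moreover,
$$\frac{\sigma^2}{4}\,I\leq K\leq2\sigma^2I\quad;\quad-\frac45\,I\leq F\leq\frac{C\log_2q}{\log q}\,I\quad;\quad\log\det R=O\!\left(\frac n{\log q}\right).$$
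\end{lemma}

\begin{proof}
By \eqref{eq:v} and the bound $\mu_\bh(\chi_0)\leq n/\varphi$, one has $K/\varphi=(\log q)I-W_A+O(1)$. The first two claims follow by separating the diagonal. The upper bounds on $K$ and $F$ come from $v(\chi)\leq\log q+O(\log_2q)$.

At most $q^{1/3+o(1)}$ characters have a conductor $q_\chi\leq q^{1/3}$, so
\begin{equation}\label{eq:smallcond}
\mu_\bh\{\chi\,|\,q_\chi\leq q^{1/3}\}\leq q^{-1/6+o(1)}.
\end{equation}
The other characters satisfy $v(\chi)\geq(\frac13-o(1))\log q$, whence the lower bounds. Finally, $\tr F=0$, so $\log\det R=O(\tr F^2)$; and $\tr((W_A^\circ)^2)\ll n\log q$ by \eqref{eq:W}.
\end{proof}

\subsection{Entropy and spectral norm}\label{subsec:norm}
Let $\alpha$ be a random element of $A$, and denote Shannon's entropy by $\Ent$. To know the coset $\alpha G_p$ is to know all the components of $\alpha$ except the one in $G_p$. The chain rule therefore gives Han's inequality (see \cite[Chapter 4]{BLM13}):
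\begin{equation}\label{eq:han}
\sum_{p\mid q}\Ent(\alpha\,|\,\alpha G_p)\leq\Ent(\alpha)\leq\log n.
\end{equation}

\begin{lemma}\label{lem:entropy}
For every unit vector $\bh\in\R^n$,
$$\sum_{d\mid q,\ d\leq n}\Lambda(d)\ \bh^t(P_d)_A\bh\ll\log n.$$
\end{lemma}

\begin{proof}
We start with the terms where $d=p$ is prime. Let $\pi_1\geq\cdots\geq\pi_k$ be a probability vector. Since $\pi_j\leq1/j$, the Cauchy--Schwarz inequality gives
$$\Bigg(\sum_{j=1}^k\sqrt{\pi_j}\Bigg)^{\!2}\leq2+2\Bigg(\sum_{j=2}^k\pi_j\log j\Bigg)\sum_{j=2}^k\frac1{\log j}\leq2+\frac{Ck}{\log2k}\,\Ent(\pi).$$
Let $\alpha$ have law $\bh^2$. We apply this inequality to the conditional law of $\alpha$ on each coset of $N_p$, with $k=|N_p|\in\{p-1,p\}$. Summing over the cosets, we get
$$(\log p)\ \bh^t(P_p)_A\bh\ll\frac{\log p}{p}+\Ent(\alpha\,|\,\alpha N_p)\leq\frac{\log p}{p}+\Ent(\alpha\,|\,\alpha G_p).$$
By \eqref{eq:han}, the sum over the primes $p\leq n$ dividing $q$ is $O(\log n)$.

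The other terms contribute at most $\sum_\chi\mu_\bh(\chi)\ell(\chi)$, where $\ell(\chi)$ is the sum of $\log p$ over the divisors $p^j$ of $q/q_\chi$ with $j\geq2$. The components of a uniform character are independent, so
$$\frac1\varphi\sum_\chi\E^{\ell(\chi)/2}\leq\prod_p\Bigg(1+\sum_{j\geq2}\frac{p^{(j-1)/2}}{\varphi(p^j)}\Bigg)\ll1.$$
By Jensen's inequality and the bound $\mu_\bh\leq n/\varphi$, their contribution is at most $2\log(Cn)$.
\end{proof}

To treat $T$, we pass from moments to a spectral norm by H\"older's inequality, as Lewko and Radziwi{\l}{\l} do for GCD sums \cite{LR17}.

\begin{proposition}[Spectral norm of the correlations]\label{prop:norm}
One has $\|T_A\|\ll L_n$ and $\|F\|\ll H/\log q$. If $q$ is prime, $n\to\infty$ and $\log n\leq\sqrt{\log q}$, then $\|F\|\leq(2+o(1))L_n/\log q$.
\end{proposition}

\begin{proof}
Fix a unit vector $\bh$. We examine three contributions.\medskip

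\noindent\emph{Primes that do not divide $q$.} Set $k=\lceil\log8n\rceil$. If $y^k\geq q$, then $\log y\ll L_n$, and the trivial bound $O(\log y)$ is sufficient. Otherwise, set $z=k\log k$ and $S(\chi)=\sum_{z<p\leq y}\chi(p)(\log p)/p$. By orthogonality,
$$\frac1\varphi\sum_\chi|S(\chi)|^{2k}\leq k!\,\Bigg(\sum_{p>z}\frac{\log^2p}{p^2}\Bigg)^{\!k}\leq C^k.$$
Hence $\sum_\chi\mu_\bh(\chi)|S(\chi)|\leq(nC^k)^{1/2k}\ll1$. Adding the primes $p\leq z$, we obtain a contribution to $|\bh^tT_A\bh|$ of at most $2\log z+O(1)$, which is $(2+o(1))L_n$ as $n\to\infty$. If $q$ is prime, there is no other term in $T$, and $\|V_A\|\leq n(\log q)/\varphi$ and $T(1)=0$. This proves the last assertion.\medskip

\noindent\emph{Primes that divide $q$.} For these primes, $\chi^*(p)=0$ unless $p\mid q/q_\chi$. This event has $\mu_\bh$-probability at most $n/(p-1)$, so the primes $p>n$ contribute $O(1)$. Let $j(\chi)$ be the number of primes $p\leq n$ that divide $q/q_\chi$. The sum of $(\log p)/p$ over these primes is $O(\log(2+j(\chi)))$. The $\mu_\bh$-mean of $j$ is $O(\log n)$ by Lemma \ref{lem:entropy}, so by concavity the contribution is $O(L_n)$. Thus, $\|T_A\|\ll L_n$.\medskip

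\noindent\emph{The kernel $V$.} Set $Q=\gcd(q,\mathrm{lcm}(1,\ldots,n))$. The terms $d\leq n$ form a positive semidefinite matrix, with norm at most $\min(\log Q,C\log n)$. If $Q\leq n$, then $\log Q\leq D$. Otherwise $Q$, being a product of prime powers that do not exceed $n$, has a divisor in $[\sqrt n,n]$, and then $\log n\leq2D$.

Consider now the terms $d>n$. For $u\neq1$, only the powers of one prime contribute to $V(u)$. If $d$ is the smallest of them, their sum is $O((\log d)/d)=O(D/n)$. Summing along the rows, we conclude that $\|V_A^\circ\|\ll D$. Lemma \ref{lem:basic} ends the proof.
\end{proof}

\section{Asymptotics of the probability of an ordering}\label{sec:cones}

We now compare the law of $\bX$ with the Gaussian law $\mathcal N(\mathbf0,K)$ on the cone $\cone$. In Section \ref{subsec:tilt}, we tilt the law towards each relevant point and prove a local limit theorem for the tilted law. In Section \ref{subsec:sector}, we study the resulting spherical integral.

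\subsection{Exponential change of measure}\label{subsec:tilt}
For $\bh\in\R^n$, let $\proba_\bh$ be the probability measure with density $\E^{\scal{\bh}{\bX}-\LL(\bh)}$. Under $\proba_\bh$, the variables $U_{\chi,\gamma}$ remain independent, with densities on the circle proportional to $\exp(w_\gamma\Re(\widehat\bh(\chi)u))$.

\begin{lemma}\label{lem:decay}
If $|\widehat\bh(\chi)|\leq\frac14$ for all $\chi$, then for every $\bxi\in\R^n$,
$$\left|\esper_\bh[\E^{\I\scal{\bxi}{\bX}}]\right|\leq\prod_\chi\left(1+c\,|\widehat\bxi(\chi)|^2\right)^{-4\log3q_\chi}.$$
\end{lemma}

\begin{proof}
Let $U$ have a density proportional to $\E^{\Re(\kappa u)}$, with $|\kappa|\leq1$. Uniformly in $\kappa$, the modulus of $\esper[\E^{\I\Re(zU)}]$ is at most $1-c|z|^2$ near $z=0$. It is bounded away from $1$ on compact sets that avoid $0$, and it is $O(|z|^{-1/2})$ by stationary phase. So it is everywhere at most $(1+c|z|^2)^{-1/4}$, with a smaller $c$. We apply this to the ordinates $\gamma\leq T_0$ and use \eqref{eq:zeros}.
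\end{proof}

\begin{theorem}[Gaussian approximation of an ordering]\label{thm:gauss}
If $2\leq n\leq q^{1/2-\varepsilon}$, then
$$\delta=\proba[\mathcal N(\mathbf0,K)\in\cone]\ \exp\!\left(O(nq^{-\varepsilon})\right).$$
\end{theorem}

\begin{proof}
Set $M=\log^2q$ and $\eta=(Mn/\sigma)^2$. As $\sigma^2\geq q$, we have $\eta\leq M^2q^{-2\varepsilon}$. Let $\Omega\subset\R^n$ be the ball with center $\mathbf0$ and radius $M\sqrt n/\sigma$. On $\Omega$, one has $|\widehat\bh(\chi)|^2\leq\eta$. We fix $\bx$ with $\|\bx\|\leq2\sigma\sqrt n\log q$, and we estimate the density $f$ of $\bX$ at this point.\medskip

\noindent\emph{Choice of the tilt.} The log-Laplace transform of the uniform law on the circle is even, and analytic near the origin of $\mathbb C^2$. So, at a point of small norm $s$, its Hessian is $\frac12I+O(s^2)$ and its third derivatives are $O(s)$. Consequently, for $\bh\in\Omega$, the covariance matrix $K_\bh=\nabla^2\LL(\bh)$ lies between $(1-C\eta)K$ and $(1+C\eta)K$, and
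$$\LL(\bh)=\tfrac12(1+O(\eta))\,\bh^tK\bh.$$
The function $\scal\bh\bx-\LL(\bh)$ is thus negative on $\partial\Omega$. It reaches its maximum over $\Omega$ at an interior point $\bh$, which satisfies $\esper_\bh[\bX]=\bx$. Since $2K^{-1}\bx\in\Omega$, comparison with the two quadratic functions gives
\begin{equation}\label{eq:legendre}
\scal\bh\bx-\LL(\bh)=\tfrac12\,\bx^tK^{-1}\bx+O(\eta\,n\log^2q).
\end{equation}
Denote $\Phi(\bxi)=\esper_\bh[\E^{\I\scal{\bxi}{\bX-\bx}}]$ and $\mathcal I=(2\pi)^{n/2}(\det K_\bh)^{-1/2}\geq\sigma^{-n}$. We claim that
\begin{equation}\label{eq:llt}
\int_{\R^n}\Phi(\bxi)\,d\bxi=\mathcal I\,(1+O(\eta)).
\end{equation}

\noindent\emph{Frequencies in $\Omega$.} By Taylor's formula and the bound $\sum_\gamma w_\gamma^4\ll\log q$, one has on $\Omega$
$$\Phi(\bxi)=\exp\!\left(-\tfrac12\,\bxi^tK_\bh\bxi+O(S_3+S_4)\right),$$
with
$$S_3=\log q\,\sum_\chi|\widehat\bh(\chi)|\,|\widehat\bxi(\chi)|^3\qquad;\qquad S_4=\log q\,\sum_\chi|\widehat\bxi(\chi)|^4.$$
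Let $\bxi$ be random with law $\mathcal N(\mathbf0,K_\bh^{-1})$, and $k\in\{3,4\}$. Then $\esper[|\widehat\bxi(\chi)|^k]\ll(\sqrt n/\sigma)^k$. As $\sum_\chi|\widehat\bh(\chi)|\leq\varphi\|\bh\|$, we get $\esper[S_k]\ll\eta$.

On the other hand, \eqref{eq:parseval} shows that $S_k\leq s:=\eta M^2n$ on $\Omega$. Now $S_k^{1/k}$ is a seminorm. As a function of the standard Gaussian vector $K_\bh^{1/2}\bxi$, it is therefore Lipschitz with constant $l_k=Cs^{1/k}/(M\sqrt n)$. Write the positive part of its deviation from the mean as $l_k\Delta_k$. On $\Omega$ one has $l_k\Delta_k\leq s^{1/k}$, so
$$S_k\ll\esper[S_k]+(l_k\Delta_k)^k\ll\eta+s^{1-2/k}\,l_k^2\,\Delta_k^2\ll\eta\,(1+\Delta_k^2).$$
By \eqref{eq:conc} and the Cauchy--Schwarz inequality, $\esper[(\E^{C(S_3+S_4)}-1)1_\Omega]\ll\eta$. Since $\proba[\bxi\notin\Omega]\leq\E^{-cM^2n}$, the integral of $\Phi$ over $\Omega$ is $\mathcal I\,(1+O(\eta))$.\medskip

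\noindent\emph{Frequencies outside $\Omega$.} By concavity and \eqref{eq:parseval},
$$\log\left(1+c|\widehat\bxi(\chi)|^2\right)\geq\frac{|\widehat\bxi(\chi)|^2}{n\|\bxi\|^2}\,\log\left(1+cn\|\bxi\|^2\right).$$
We sum over the characters with $q_\chi>q^{1/3}$. Lemma \ref{lem:decay} and \eqref{eq:smallcond} yield
$$|\Phi(\bxi)|\leq(1+cn\|\bxi\|^2)^{-2N},\qquad\text{with }N=\frac{\sigma^2}{4n}\geq2n.$$
Outside $\Omega$, one factor $(1+cn\|\bxi\|^2)^{-N}$ is at most $(1+c\eta)^{-N}\leq\E^{-cM^2n/8}$. The integral over $\R^n$ of the other factor is
$$\left(\frac{\pi}{cn}\right)^{n/2}\frac{\Gamma(N-n/2)}{\Gamma(N)}\leq\left(\frac C\sigma\right)^n.$$
The product of these two bounds is $O(\eta\,\mathcal I)$, and \eqref{eq:llt} is proved.\medskip

\noindent\emph{Conclusion.} By Fourier inversion, $f(\bx)=\E^{\LL(\bh)-\scal\bh\bx}(2\pi)^{-n}\int\Phi$. Let $g$ be the density of $\mathcal N(\mathbf0,K)$. Since $\det K_\bh=\E^{O(n\eta)}\det K$, Equations \eqref{eq:legendre} and \eqref{eq:llt} give $f(\bx)=g(\bx)\exp(O(nq^{-\varepsilon}))$. Next, $\|\brho\|\leq q^{o(1)}\sqrt n$, so a translation by $\brho$ changes $\log g$ by at most $nq^{o(1)}/\sigma$. Hence,
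$$f(\bx+\brho)=g(\bx)\exp(O(nq^{-\varepsilon}))\qquad\text{for }\|\bx\|\leq\sigma\sqrt n\log q.$$
The two laws are sub-Gaussian, so both give a mass at most $\E^{-cn\log^2q}$ to the complement of this ball. This is negligible, because the bounds on $K$ imply $\int_\cone g\geq8^{-n/2}/n!$. We conclude by integrating over $\cone$.
\end{proof}

\subsection{The spherical integral}\label{subsec:sector}
Let $\bZ$ be a standard Gaussian vector of $\R^n$ rearranged in decreasing order. The vector $\bs=\bZ/\|\bZ\|$ is uniform on $\cone\cap\mathbb S^{n-1}$.

\begin{corollary}[Loss of symmetry]\label{cor:sector}
If $2\leq n\leq q^{1/2-\varepsilon}$, then
\begin{align*}
\log(n!\,\delta)&=\log\esper\!\left[\exp\!\left(\tfrac12\,\bZ^t(I-R^{-1})\bZ\right)\right]+O\!\left(\frac n{\log q}\right)\\
&=\log\esper\!\left[(\bs^tR^{-1}\bs)^{-n/2}\right]+O\!\left(\frac n{\log q}\right).
\end{align*}
\end{corollary}

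\begin{proof}
The first expectation is equal to $n!\,(\det R)^{1/2}\,\proba[\mathcal N(\mathbf0,R)\in\cone]$. So is the second, by integration in polar coordinates. We then apply Theorem \ref{thm:gauss} and Lemma \ref{lem:basic}.
\end{proof}

\begin{proposition}[Upper bounds on the bias]\label{prop:upper}
Suppose that $2\leq n\leq q^{1/2-\varepsilon}$.
\begin{enumerate}
\item One has $|\log(n!\,\delta)|\ll nH/\log q$.
\item If $q$ is prime, $n\to\infty$ and $\log n\leq\sqrt{\log q}$, then $|\log(n!\,\delta)|\leq(1+o(1))\,nL_n/\log q$.
\item For any $q$, if $n\leq(\log q)^{3/2}$, then $\log(n!\,\delta)\leq CnL_n/\log q$.
\end{enumerate}
\end{proposition}

\begin{proof}
The number $(\bs^tR^{-1}\bs)^{-1}$ lies between the extreme eigenvalues of $R$. So (1) and (2) follow from Corollary \ref{cor:sector}, Lemma \ref{lem:basic} and Proposition \ref{prop:norm}.

For (3), let $k(a)$ be the number of primes $p\mid q$ such that $A\cap aG_p\neq\{a\}$. Equation \eqref{eq:han} with $\alpha$ uniform gives $\sum_{a\in A}k(a)\ll n\log n$. If $e(a)=\log(\E+k(a))$, then by concavity $\sum_ae(a)^2\ll nL_n^2$. On a coset of $N_d$, the quantity $-\sum_{a\neq a'}h(a)h(a')$ is at most $\sum_ah(a)^2$, and it vanishes if the coset contains only one point of $A$. Therefore, $-V_A^\circ\leq C\,\mathrm{diag}(e)$. Using $I-R^{-1}\leq F$, $\|T_A\|\ll L_n$ and the Cauchy--Schwarz inequality, we obtain
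$$\bZ^t(I-R^{-1})\bZ\leq\frac C{\log q}\sum_{i=1}^n(e(a_i)+L_n)(Z^{(i)})^2\leq\theta\,\|\bZ\|_4^2,\qquad\text{with }\theta\ll\frac{\sqrt n\,L_n}{\log q}=o(1).$$
The $\ell^4$-norm is $1$-Lipschitz, invariant by rearrangement, and has mean at most $(3n)^{1/4}$. By \eqref{eq:conc}, $\log\esper[\E^{\theta\|\bZ\|_4^2}]\ll\theta\sqrt n$, which proves (3).
\end{proof}

For the lower bounds, we use the fact that $\bZ$ is close to its mean $\bm=\esper[\bZ]$. Set
$$\kappa_n=n^{-1/2}\left(1+\esper[\|\bZ-\bm\|^2]^{1/2}\right).$$
Then $\kappa_n\to0$. Indeed, if $\bZ'$ is an independent copy of $\bZ$, then $\|\bZ-\bZ'\|^2/n$ is the squared quadratic Wasserstein distance between two empirical measures of the Gaussian law, and its expectation goes to $0$. In particular, $\|\bm\|^2\sim n$. Recall also that $m^{(n+1-i)}=-m^{(i)}$, that $m^{(1)}\ll\sqrt{\log n}$, and that $m^{(i)}\geq\frac12$ for $i\leq n/4$ when $n$ is large.

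\begin{lemma}\label{lem:scores}
If $S$ is a symmetric matrix with $s=\|S\|\leq\frac1{16}$, then
$$\log\esper\!\left[\exp\!\left(\tfrac12\,\bZ^tS\bZ\right)\right]=\tfrac12\,\bm^tS\bm+O\big(ns(s+\kappa_n)\big).$$
\end{lemma}

\begin{proof}
Rearrangement is $1$-Lipschitz, so $\|\bZ-\bm\|\leq\kappa_n\sqrt n+\Delta$, with $\Delta$ as in \eqref{eq:conc}. With $\tau=8s+n^{-1/2}$, we have
\begin{align*}
|\bZ^tS\bZ-\bm^tS\bm|&\leq s\left(2\sqrt n\,\|\bZ-\bm\|+\|\bZ-\bm\|^2\right)\\
&\leq Csn(\kappa_n+\tau)+\left(\frac s\tau+2s\right)\Delta^2.
\end{align*}
The coefficient of $\Delta^2$ is at most $\min(\frac14,3s\sqrt n)$. The upper bound follows from \eqref{eq:conc}, and the lower bound from Jensen's inequality.
\end{proof}

Since $I-R^{-1}=F+O(\|F\|^2)$, we deduce that, if $n\leq q^{1/2-\varepsilon}$ and $\|F\|\leq\frac1{20}$, then
\begin{equation}\label{eq:expansion}
\log(n!\,\delta)=\tfrac12\,\bm^tF\bm+O\!\left(n\|F\|\,(\|F\|+\kappa_n)+\frac n{\log q}\right).
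\end{equation}

\section{Examples of biased races}\label{sec:examples}

In Section \ref{subsec:blocks}, we construct races that account for the two terms of $H$. This yields the main theorems (Section \ref{subsec:thresholds}). Section \ref{subsec:complete} deals with a different, non-Gaussian source of bias.

\subsection{Races made of blocks}\label{subsec:blocks}
In this paragraph, $n$ is large and at most $q^{1/2-\varepsilon}$. As in \cite{FHL19}, we accumulate the effects of groups of contestants that are almost uncorrelated with each other. Our groups are larger, and they are of two new kinds.

Let $B_1,\ldots,B_k$ be subsets of $G$ whose sizes add up to $n$, and translate them by independent uniform elements of $G$. Consider the sum of $W(a/a')+1_{a=a'}$ over the pairs $(a,a')$ taken from distinct translates. By \eqref{eq:W}, its expectation is $O(n^2(\log q)/\varphi)$, which is less than $1$. So one can choose disjoint translates whose union $A$ satisfies
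\begin{equation}\label{eq:blocks}
\bar vF=-\bigoplus_{j=1}^kW_{B_j}^\circ+O(1).
\end{equation}
We remain free to assign the ranks $1,\ldots,n$ to the elements of $A$.\medskip

The first blocks are multiplicative boxes, modelled on the extremal sets for GCD sums \cite{Gal49}. Fix an even integer $J\geq2$, and let $\PP$ be the set of primes in $(2J,(\log n)/(20J)]$. Then $\prod_{p\in\PP}p^J\leq n^{1/10}$. For $p\in\PP$, we set $u_p=p$ if $p\nmid q$. If $p\mid q$, we take for $u_p$ a generator of $N_p$, which is cyclic of order $p$ or $p-1$. Define
$$B=\Bigg\{\prod_{p\in\PP}u_p^{e_p}\ \Bigg|\ 0\leq e_p<J\Bigg\}\qquad;\qquad\bh_+=1\qquad;\qquad\bh_-=(-1)^{\sum_pe_p}.$$

\begin{lemma}\label{lem:box}
The products that define $B$ are distinct, $\|W_B^\circ\|\ll_JL_n$, and
$$\pm\,\frac{\bh_\pm^tW_B^\circ\,\bh_\pm}{|B|}\geq\beta L_n-O_J(1),$$
where $\beta=1$ for a general modulus, and $\beta=2-2/J$ for a prime modulus.
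\end{lemma}

\begin{proof}
Consider $u=\prod_pu_p^{e_p}$ with $|e_p|<J$. Suppose that $u\equiv b\pmod k$, where $k\geq\sqrt q$ is a divisor of $q$, and $b$ is $1$ or a prime at most $y$. Let $Q$ be the product of the primes of $\PP$ that divide $q$. For these primes, $u_p\equiv1$ modulo $\gcd(k,q/Q)$, which is at least $q^{9/20}$. After clearing denominators, we get a congruence between two positive integers at most $yq^{1/20}$. So we have an equality of rational numbers:
\begin{equation}\label{eq:rational}
\prod_{p\in\PP,\ p\nmid q}p^{e_p}=b.
\end{equation}
Moreover, the $u_p$ with $p\mid q$ lie in distinct factors $G_p$ and have order at least $2J$. Taking $k=q$ and $b=1$, we see that $u=1$ only if all the $e_p$ vanish. This is the first claim.

Suppose now that $u\neq1$. The terms of $W(u)$ with $d>\sqrt q$ or $q^{(p)}<\sqrt q$ add up to $O(q^{-1/2}\log q)$, so they contribute $O(1)$ to the matrix $W_B^\circ$. To the other terms we can apply \eqref{eq:rational}.
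\begin{itemize}
\item A term of $T$ is non-zero only if $u=u_p^{\pm1}$ with $p\in\PP$ and $p\nmid q$. It is then equal to $(\log p)/p$.
\item The terms of $V$ vanish unless $u$ is a power of a single $u_p$ with $p\mid q$. Their sum is then a number $c_p$ independent of the exponent, with $(\log p)/p\leq c_p\ll(\log p)/p$.
\end{itemize}
So, up to $O(1)$, the matrix $W_B^\circ$ only connects points on a line of the box. Each line carries a path with weight $(\log p)/p$ if $p\nmid q$, and a complete graph with weight $c_p$ if $p\mid q$. The row sums are $O_J(L_n)$. A direction $p\nmid q$ contributes $\pm(2-2/J)(\log p)/p$ to $\bh_\pm^tW_B^\circ\bh_\pm/|B|$. A direction $p\mid q$ contributes $(J-1)c_p$ for $\bh_+$, and $-c_p$ for $\bh_-$. Finally, $\sum_{p\in\PP}(\log p)/p=L_n+O_J(1)$.
\end{proof}

\begin{proposition}[Bias created by small primes]\label{prop:primes}
With $\beta$ as above, as $n\to\infty$ with $n\leq q^{1/2-\varepsilon}$,
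$$\pm\log\Pi^\pm(q,n)\geq\left(\frac\beta2-o_J(1)\right)\frac{nL_n}{\log q}.$$
\end{proposition}

\begin{proof}
In \eqref{eq:blocks}, we take $\lfloor n/|B|\rfloor$ copies of $B$, completed by singletons. Then $\|F\|\ll_JL_n/\log q$. We consider two rankings.
\begin{itemize}
\item For $\bh=\bh_+$, each copy of $B$ receives a run of $|B|$ consecutive ranks.
\item For $\bh=\bh_-$, the points of a copy where $\bh_-=1$ receive a run of $|B|/2$ consecutive ranks $i\leq n/2$. The other points of the copy receive the opposite ranks $n+1-i$.
\end{itemize}
Let $\bm'$ be obtained by averaging $\bm$ on each run, and by putting $0$ on the singletons. As $\bm$ is monotone, $\|\bm-\bm'\|^2\ll|B|\log n=o(n)$. On each copy of $B$, the vector $\bm'$ is proportional to $\bh$. Since $\|\bm'\|^2\sim n$, it follows that
$$\bm^tF\bm=-\frac n{\log q}\left(\frac{\bh^tW_B^\circ\bh}{|B|}+o_J(L_n)\right).$$
We conclude by Lemma \ref{lem:box} and \eqref{eq:expansion}: the first ranking is rare, and the second one is frequent.
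\end{proof}

The second blocks are parts of the subgroups $N_d$.

\begin{proposition}[Bias created by a divisor]\label{prop:divisor}
There is a constant $C_1$ such that, if $n$ is large, $n\leq q^{1/2-\varepsilon}$ and $D\geq C_1L_n$, then $-\log\Pi^-(q,n)\gg nD/\log q$.
\end{proposition}

\begin{proof}
Let $d$ attain the maximum that defines $D$. As $D\geq1$, we have $d\leq n^2$. Choose $B\subset N_d$ of size $\min(|N_d|,\lfloor n/4\rfloor)$. The kernel $W$ is pointwise at least $V'=\sum_{e\mid d}\Lambda(e)P_e$. For $e\mid d$ one has $\widehat{P_e}\geq\widehat{P_d}$, so $V'_B\geq(\log d)(P_d)_B$ as quadratic forms. Since $V'(1)\ll\log_2(8d)\ll L_n$, we get for $C_1$ large enough
$$\frac1{|B|}\sum_{a\neq a'\in B}W(a/a')\geq\frac{|B|}{|N_d|}\log d-O(L_n)\geq\frac D5-O(L_n)\geq\frac D{10}.$$
In \eqref{eq:blocks}, we take copies of $B$ of total size between $n/8$ and $n/4$, completed by singletons. We give the first ranks to the copies of $B$. Since $W\geq0$ and $m^{(i)}\geq\frac12$ on these ranks,
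$$\bm^tF\bm\leq-\frac{cnD}{\log q}.$$
By Proposition \ref{prop:norm}, $\|F\|\ll D/\log q$. If $D\leq c_1\log q$ with $c_1$ small enough, then \eqref{eq:expansion} proves the claim.

If $D>c_1\log q$, then $\bm^tF\bm\leq-c_2n$. By Lemma \ref{lem:basic}, $\|F\|\leq1$, and for any $\theta\in(0,1)$,
$$I-R^{-1}\leq F\leq\theta F+\frac{C\log_2q}{\log q}\,I.$$
We apply Lemma \ref{lem:scores} to the last matrix, with $\theta$ a small constant. By Corollary \ref{cor:sector},
$$\log(n!\,\delta)\leq-\tfrac12c_2\theta n+O(n\theta(\theta+\kappa_n))+o(n)\leq-c_3n.$$
This is sufficient, because $D\leq\log q$.
\end{proof}

\subsection{The size of the bias and the two thresholds}\label{subsec:thresholds}
We can now match the upper and the lower bounds.

\begin{theorem}[Size of the extreme biases]\label{thm:size}
Assume GRH and LI. There is an absolute constant $n_1$ such that, for $q\geq q_0(\varepsilon)$ and $n_1\leq n\leq q^{1/2-\varepsilon}$,
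$$-\log\Pi^-(q,n)\asymp\frac{n\,H(q,n)}{\log q}\qquad;\qquad\frac{n\log\log n}{\log q}\ll\log\Pi^+(q,n)\ll\frac{n\,H(q,n)}{\log q}.$$
If moreover $n\leq(\log q)^{3/2}$, then $\log\Pi^+(q,n)\asymp n(\log\log n)/\log q$. Finally, if $q$ is prime, $n\to\infty$ and $\log n\leq\sqrt{\log q}$, then
$$\log\Pi^\pm(q,n)=\pm(1+o(1))\,\frac{n\log\log n}{\log q}.$$
\end{theorem}

\begin{proof}
The upper bounds are those of Proposition \ref{prop:upper}. The lower bounds follow from Proposition \ref{prop:primes} with $J=2$, and from Proposition \ref{prop:divisor} when $D\geq C_1L_n$. For a prime modulus, we use Proposition \ref{prop:primes} with $J$ arbitrarily large.
\end{proof}

\begin{theorem}[Thresholds for the loss of symmetry]\label{thm:thresholds}
Assume GRH and LI. Let $q\to\infty$ along any sequence of integers, with $2\leq n=n(q)\leq\varphi(q)$.
\begin{enumerate}
\item $\Pi^+(q,n)\to1$ if and only if $n/n_+(q)\to0$, and $\Pi^+(q,n)\to\infty$ if and only if $n/n_+(q)\to\infty$.
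\item $\Pi^-(q,n)\to1$ if and only if $n/n_-(q)\to0$, and $\Pi^-(q,n)\to0$ if and only if $n/n_-(q)\to\infty$.
\end{enumerate}
In particular, $\delta\sim1/n!$ uniformly in the contestants if and only if $n=o(n_-(q))$.
\end{theorem}

\begin{proof}
A new contestant can be inserted at $n+1$ places in an ordering. So $n!\,\delta$ is the mean of $n+1$ numbers of the form $(n+1)!\,\delta'$. It follows that $\Pi^+$ is non-decreasing in $n$, and that $\Pi^-$ is non-increasing.

Next, $H(q,x)\leq H(q,\lambda x)\leq\lambda H(q,x)$ for $\lambda\geq1$. Hence, for any fixed $\lambda>0$ and $q$ large enough, Theorem \ref{thm:size} gives
$$\log\Pi^+(q,\lfloor\lambda n_+\rfloor)\asymp\lambda\qquad;\qquad\min(\lambda,\lambda^2)\ll-\log\Pi^-(q,\lfloor\lambda n_-\rfloor)\ll\max(\lambda,\lambda^2),$$
with absolute constants. The four equivalences follow by monotonicity. The last sentence holds because $n_-\ll n_+$.
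\end{proof}

\begin{example}[Prime moduli]
If $q$ is prime, then $n_-\sim n_+=\log q/\log_3q$. In the critical window $n\sim\lambda\log q/\log_3q$, the extreme values of $n!\,\delta$ converge to $\E^{\lambda}$ and $\E^{-\lambda}$.
\end{example}

\begin{example}[Smooth moduli]
If $q$ is a power of $2$ or a product of the first primes, then $D(q,x)\asymp\log x$ for $x\leq\log q$, so $n_-\asymp\log q/\log_2q$. Take $n$ with $n/n_-\to\infty$ and $n/n_+\to0$. Then every ordering has density at most $(1+o(1))/n!$, while some orderings have density $o(1/n!)$.
\end{example}

\subsection{Races outside the Gaussian range}\label{subsec:complete}
We now allow any $n\leq\varphi$. The variables $Y_\chi$ have much lighter tails than Gaussian variables, a phenomenon that goes back to Montgomery \cite{Mon80}. If an ordering is correlated with only a few characters, this forces the contestants to be abnormally close to each other.

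Set $\widetilde\bX=(\bX-\brho)/\sqrt\varphi$. Let $(\mathbf e_j)$ be the orthonormal basis of $\R^G$ formed by the normalised real characters, and by the normalised real and imaginary parts of one character in each conjugate pair. The density bound in the next proof is obtained by the method of Ball \cite{Bal89} and of Rudelson and Vershynin \cite{RV15}.

\begin{lemma}\label{lem:wiener}
The density of $\widetilde\bX$ is at most $C^n$. Moreover, let $\bh$ be equal to $1$ on the first $\lfloor n/2\rfloor$ contestants, to $-1$ on the last $\lfloor n/2\rfloor$ contestants, and to $0$ elsewhere. Then
$$n!\,\delta\leq\left(\frac{C\omega\sqrt\varphi\,\log^2q}{n}\right)^{\!n},\qquad\text{with }\omega=\frac1\varphi\sum_\chi|\widehat\bh(\chi)|\geq1.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:decay}, the modulus of the Fourier transform of $\widetilde\bX$ is at most $\prod_j(1+c\scal{\bxi}{\mathbf e_j}^2)^{-1}$. Write the non-zero projections of the $\mathbf e_j$ on $\R^A$ as $\sqrt{t_j}\,\mathbf u_j$, with $\|\mathbf u_j\|=1$ and $t_j\leq1$. Then $\sum_jt_j\mathbf u_j\mathbf u_j^t=I$ and $\sum_jt_j=n$. In this situation, the Brascamp--Lieb inequality \cite{Bal89} states that
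$$\int_{\R^n}\prod_jf_j(\scal\bxi{\mathbf u_j})^{t_j}\,d\bxi\leq\prod_j\left(\int_\R f_j\right)^{t_j}$$
for non-negative functions $f_j$. We take $f_j(s)=(1+ct_js^2)^{-1/t_j}\leq(1+cs^2)^{-1}$. The first claim follows by Fourier inversion.

By the count of zeros, $\sum_{0<\gamma\leq q^2}w_\gamma\ll\log^2q$ and $\sum_{\gamma>q^2}w_\gamma^2\ll q^{-2}\log q$. So, by Hoeffding's inequality, $\max_\chi|Y_\chi|\leq C\log^2q$ outside an event of probability at most $\exp(-q^{3/2})$. This probability is less than $n^{-n}/n!$ and can be neglected.

On the complementary event, the value $\bx$ of $\widetilde\bX$ satisfies $\|\bx\|_\infty\leq\Theta$ and $\scal\bh\bx\leq\Theta$, with $\Theta=C\omega\sqrt\varphi\log^2q$. If $\bx\in\cone$ has median $b$, then $\sum_i|x^{(i)}-b|=\scal\bh\bx$. Rounding $b$ to a multiple of $\Theta/n$, we see that $\bx$ lies in one of $2n+1$ balls for the $\ell^1$-norm, with radius $2\Theta$ and center on the diagonal. Each ball has volume $(4\Theta)^n/n!$, and a fraction $1/n!$ of this volume is in $\cone$. The bound on the density ends the proof.
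\end{proof}

\begin{theorem}[Very large races]\label{thm:complete}
Assume GRH and LI.
\begin{enumerate}
\item If $q$ is prime, $g$ is a primitive root modulo $q$ and $2\leq n\leq q-1$, then
$$n!\,\delta(q;g,g^2,\ldots,g^n)\leq\left(\frac{C\sqrt q\,\log^3q}{n}\right)^{\!n}.$$
\item For any modulus $q$ and $n=\varphi(q)$,
$$\log\Pi^+=O(\varphi\log_2q)\qquad;\qquad\log\Pi^-=-\tfrac12\,\varphi\log\varphi+O(\varphi\log_2q).$$
The second estimate also holds for $\log(\varphi!\,\delta)$ whenever some real non-principal character is constant on the first half of the contestants.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1), $\widehat\bh(\chi)$ is a difference of two geometric sums, so $\omega\ll\log q$, and we apply Lemma \ref{lem:wiener}.

Suppose now that $n=\varphi$. By sub-Gaussianity, $\|\widetilde\bX\|\leq\sqrt\varphi\log^2q$ outside an event of probability at most $\exp(-c\varphi\log^3q)$. The ball with this radius has volume at most $(C\log^2q)^\varphi$. The bound on the density then gives the estimate of $\Pi^+$. For the special orderings, $\pm\bh$ is a character, so $\omega=1$ and Lemma \ref{lem:wiener} gives the required upper bound.

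It remains to bound $\delta$ from below for every ordering. In the basis $(\mathbf e_j)$, the vector $\bX/\sqrt\varphi$ splits into independent components of dimension one or two. Up to an isometry, they are $\Re Y_\chi$ for $\chi$ real, and $(Y_\chi+\overline{Y_{\bar\chi}})/\sqrt2$ for a conjugate pair. We claim that each component has a density at least $c/\log q$ on the ball with center $0$ and radius $2$.

By \eqref{eq:zeros}, the variance of a component is of order $\log3q_\chi$, and its summands are bounded. So, after normalisation, it converges to a standard Gaussian law as $q_\chi\to\infty$. By the proof of Lemma \ref{lem:decay}, the normalised Fourier transforms are dominated by $(1+c|z|^2)^{-4}$, so the densities converge uniformly. This proves the claim except for finitely many primitive characters. For each of these, the ordinates $\gamma\leq T_0$ yield a bounded continuous density. The other ordinates yield a law with full support, because $w_\gamma\to0$ and $\sum_\gamma w_\gamma=\infty$. The convolution is continuous and positive, and the claim follows.

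The coordinates of $\brho/\sqrt\varphi$ in the basis $(\mathbf e_j)$ are $1$ for the real characters and $0$ otherwise. So the density of $\widetilde\bX$ is at least $(c/\log q)^\varphi$ on the unit ball of $\R^G$. This ball has volume at least $\varphi^{-\varphi/2}$, and a fraction $1/\varphi!$ of it lies in $\cone$.
\end{proof}

\begin{example}[Squares against non-squares]
Let $q$ be prime. Chebyshev's bias favours each non-square over each square. Yet the orderings in which all the non-squares precede all the squares are, at exponential order, the rarest ones. There are $((\varphi/2)!)^2$ of them, and their total density is $\exp(-(\frac12+o(1))\,q\log q)$. In a symmetric race it would be $2^{-(1+o(1))q}$.
\end{example}

\begin{remark}
For $q$ prime and $n\geq q^{1/2+\varepsilon}$, Theorem \ref{thm:complete} gives $-\log\Pi^-\gg_\varepsilon n\log q$. So the exponent $\frac12$ in Theorem \ref{thm:size} is optimal. Two finer questions are not settled here. We have no matching lower bound on $\Pi^-$ for general $n$ between $\sqrt q$ and $\varphi$. And when $n>(\log q)^{3/2}$ and $D$ is much larger than $\log\log n$, our two bounds on $\log\Pi^+$ are not of the same order.
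\end{remark}

\begin{thebibliography}{BLM13}

\bibitem[Bal89]{Bal89} K. Ball, \emph{Volumes of sections of cubes and related problems}, in Geometric Aspects of Functional Analysis (1987--88), Lecture Notes in Math. 1376, Springer, 1989, 251--260.

\bibitem[BLM13]{BLM13} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem[FM00]{FM00} A. Feuerverger and G. Martin, \emph{Biases in the Shanks--R\'enyi prime number race}, Experiment. Math. 9 (2000), 535--570.

\bibitem[FM13]{FM13} D. Fiorilli and G. Martin, \emph{Inequities in the Shanks--R\'enyi prime number race: an asymptotic formula for the densities}, J. Reine Angew. Math. 676 (2013), 121--212.

\bibitem[FHL19]{FHL19} K. Ford, A. J. Harper and Y. Lamzouri, \emph{Extreme biases in prime number races with many contestants}, Math. Ann. 374 (2019), 517--551.

\bibitem[G\'al49]{Gal49} I. S. G\'al, \emph{A theorem concerning Diophantine approximations}, Nieuw Arch. Wiskunde 23 (1949), 13--38.

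\bibitem[HL18]{HL18} A. J. Harper and Y. Lamzouri, \emph{Orderings of weakly correlated random variables, and prime number races with many contestants}, Probab. Theory Related Fields 170 (2018), 961--1010.

\bibitem[Lam12]{Lam12} Y. Lamzouri, \emph{The Shanks--R\'enyi prime number race with many contestants}, Math. Res. Lett. 19 (2012), 649--666.

\bibitem[Lam13]{Lam13} Y. Lamzouri, \emph{Prime number races with three or more competitors}, Math. Ann. 356 (2013), 1117--1162.

\bibitem[LR17]{LR17} M. Lewko and M. Radziwi{\l}{\l}, \emph{Refinements of G\'al's theorem and applications}, Adv. Math. 305 (2017), 280--297.

\bibitem[MN22]{MN22} P.-L. M\'eliot and A. Nikeghbali, \emph{Gaussian approximations for random vectors}, arXiv:2203.01712, 2022.

\bibitem[Mon80]{Mon80} H. L. Montgomery, \emph{The zeta function and prime numbers}, in Proceedings of the Queen's Number Theory Conference 1979, Queen's Papers in Pure and Appl. Math. 54, 1980, 1--31.

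\bibitem[MV07]{MV07} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I. Classical Theory}, Cambridge University Press, 2007.

\bibitem[RS94]{RS94} M. Rubinstein and P. Sarnak, \emph{Chebyshev's bias}, Experiment. Math. 3 (1994), 173--197.

\bibitem[RV15]{RV15} M. Rudelson and R. Vershynin, \emph{Small ball probabilities for linear images of high-dimensional distributions}, Int. Math. Res. Not. (2015), no. 19, 9594--9617.

\end{thebibliography}

\end{document}
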